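\documentclass[11pt,reqno]{amsart}
\usepackage[top=3.5cm,bottom=3cm,left=3cm,right=3cm]{geometry}
\usepackage{amsmath,amsthm,amssymb,hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\bk}{\mathbf{k}}
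\newcommand{\Gm}{\mathbf{G}_m}
\newcommand{\sF}{\mathsf{F}}
\newcommand{\sU}{\mathsf{U}}
\newcommand{\hpd}{\natural}
\newcommand{\tw}[1]{\langle #1\rangle}
\newcommand{\cHom}{\mathcal{H}\mathit{om}}
\newcommand{\bHom}{\overline{\mathrm{Hom}}}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Fun}{Fun}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\hgt}{ht}

\begin{document}

\title{Ruled joins and partial homological projective duality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Kuznetsov and Perry proved that homological projective duality commutes with categorical joins. We extend their theorem to joins along arbitrary correspondences, that is, to Lefschetz categories over $\bP(V_1\oplus\dots\oplus V_n)$ which are equivariant for rescaling the summands. For these, the duality is a composite of $n$ commuting involutions. We give a criterion for the intermediate categories to be Lefschetz, in which case they form further dual pairs, and we show that some condition is necessary. As an application, we prove the duality predicted by Gerhardus and Jockers for varieties of skew forms with a kernel vector, for every even size and every rank.
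\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Homological projective duality (HPD), due to Kuznetsov \cite{K07}, attaches to a variety over $\bP(V)$ with a Lefschetz decomposition a dual category over $\bP(V^\vee)$. It then compares the derived categories of orthogonal linear sections. The dual is hard to identify, so one looks for operations that turn one dual pair into another. The basic example is the categorical join of Kuznetsov and Perry. Their main result \cite[Theorem 4.1]{KP} is a Lefschetz equivalence
\begin{equation}\label{eq:KP}
\cJ(\cA^1,\cA^2)^\hpd\simeq\cJ((\cA^1)^\hpd,(\cA^2)^\hpd)
\end{equation}
for right strong, moderate Lefschetz categories $\cA^i$ over $\bP(V_i)$.

Thus a join can be dualized one summand of $V_1\oplus V_2$ at a time. In this paper we prove the same for categories that are not built from two factors. For a join, stopping halfway only gives another join. In general it can give a dual pair of quite different geometry.

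\subsection{Background on HPD}\label{ss:background}

We use the framework of \cite{Perry} and \cite[\S2]{KP}. A Lefschetz category $\cA$ over $\bP(V)$ has a center $\cA_0$ and a semiorthogonal decomposition
\[
\cA=\langle\cA_0,\cA_1(H),\dots,\cA_{m-1}((m-1)H)\rangle,\qquad \cA_0\supset\dots\supset\cA_{m-1},
\]
with right admissible components, as well as a similar decomposition with negative twists. It is \emph{moderate} if its length $m$ is less than $N=\rank V$. It is \emph{right strong} if each $\cA_{i+1}^\perp\cap\cA_i$ is admissible, and \emph{rectangular} if $\cA_{m-1}=\cA_0$.

The HPD category $\cA^\hpd$ is a subcategory of the universal hyperplane section of $\cA$. It is the right orthogonal to the pullbacks of $\cA_j(jH)\otimes\Perf(\bP(V^\vee))$ for $j\geq1$. The pullback of $\cA_0$ projects, under the left adjoint of the inclusion, to a subcategory $\cA_0^\hpd\subset\cA^\hpd$.

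We need the following part of \cite[Theorem 2.24 and Remark 2.21]{KP}. If $\cA$ is right strong and moderate, then $\cA^\hpd$ is a moderate Lefschetz category with center $\cA_0^\hpd$, and it is smooth and proper if $\cA$ is. If $\cA$ is also rectangular, then $\cA^\hpd$ has length $N-m$, and
\begin{equation}\label{eq:sections}
\cA_{\bP(L)}\simeq\cA^\hpd_{\bP(L^\perp)}\qquad\text{for every $L\subset V$ of corank $m$.}
\end{equation}

\subsection{Ruled joins}

Let $V=V_1\oplus\dots\oplus V_n$, and let $T=\Gm^n$ act by rescaling the summands. The \emph{ruled join} along a correspondence $\Gamma\subset\prod\bP(V_i)$ is the union of the linear spans of the tuples in $\Gamma$. The ordinary join is the case $\Gamma=X_1\times X_2$. Every irreducible $T$-invariant variety with nonzero projection to each summand is a ruled join. For example, $\mathrm{Gr}(2,A\oplus\bk)\subset\bP(\wedge^2A\oplus A)$ is the ruled join along the flag variety $\mathrm{Fl}(1,2;A)$.

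Accordingly, we call a $T$-equivariant Lefschetz category \emph{ruled}. Such a category $\cA$ has an \emph{affine cone} $\bC(\cA)$, which is linear over $[V/T]$ and restricts to $\cA$ away from the origin. For $I\subset\{1,\dots,n\}$, let $V^I$ be obtained from $V$ by dualizing the summands indexed by $I$. To a $[V/T]$-linear category $\cC$ we attach a $[V^I/T]$-linear category $\cC^{\hpd_I}$, its \emph{partial dual}.

\begin{theorem}\label{thm:main}
Let $\cA$ be a moderate ruled Lefschetz category over $\bP(V)$, and let $\cC=\bC(\cA)$.
\begin{enumerate}
\item The partial dualities are commuting involutions: $(\cC^{\hpd_I})^{\hpd_J}\simeq\cC^{\hpd_{I\triangle J}}$, where $\triangle$ is the symmetric difference and $\cC^{\hpd_\varnothing}=\cC$.
\item Their composite is HPD: $\cC^{\hpd_{\{1,\dots,n\}}}\simeq\bC(\cA^\hpd)$.
\item If $\cC^{\hpd_I}\simeq\bC(\cB)$ for a moderate ruled Lefschetz category $\cB$, then $\cC^{\hpd_{I^c}}\simeq\bC(\cB^\hpd)$.
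\item If $\cA=\cJ(\cA^1,\cA^2)$ with $\cA^1$ right strong and moderate, then $\cC^{\hpd_{\{1\}}}\simeq\bC(\cJ((\cA^1)^\hpd,\cA^2))$.
\end{enumerate}
\end{theorem}

The theorem holds over any quasi-compact separated base, without smoothness or properness assumptions. For a product correspondence it gives \eqref{eq:KP}, including the identification of centers (Corollary~\ref{cor:KP}).

\subsection{Lefschetz structures on partial duals}

The strongest statement one could hope for is that the hypothesis of part (3) always holds. This is false, even for smooth and proper $\cA$, and even if one allows immoderate $\cB$. In Theorem~\ref{thm:counter} we construct a partial dual which is not the affine cone of any Lefschetz category.

On the positive side, Theorem~\ref{thm:criterion} gives a criterion for cones of Calabi--Yau type. Suppose that the partial dual has an infinite exceptional collection, ordered in any way. If two sets of degree inequalities hold, then the collection can be mutated into a rectangular Lefschetz decomposition. The criterion is only a sufficient one. In particular, we do not know whether the degree inequalities can be dropped.

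\subsection{Applications}

Let $A$ be a vector space of dimension $2r$ over an algebraically closed field of characteristic $0$. For $0<s<r$, consider the variety
\[
D_s(A)=\{(\omega,\xi)\mid \rank\omega\leq2s,\ \omega(\xi,-)=0\}\subset\bP(\wedge^2A\oplus A^\vee).
\]
Applying our results to the Pfaffian variety of rank $2s$ in $\bP(\wedge^2(A\oplus\bk))$ gives the following.

\begin{theorem}\label{thm:pf}
Let $s+c=r$ with $s,c\geq1$. There is a smooth and proper rectangular Lefschetz category $\cD$ over $\bP(\wedge^2A\oplus A^\vee)$, of length $s(2r-1)+2c$, whose center has a full exceptional collection of $\binom rs$ objects. There are fully faithful functors
\[
\Perf(D_s(A))\to\cD,\qquad \Perf(D_c(A^\vee))\to\cD^\hpd,
\]
linear over the ambient projective spaces. They are equivalences over the open sets where the skew form has rank at least $2s$ and at least $2c$, respectively.
\end{theorem}

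In other words, $D_s(A)$ and $D_c(A^\vee)$ have homologically projectively dual categorical resolutions.

\begin{corollary}\label{cor:CY}
For every $L\subset\wedge^2A\oplus A^\vee$ of codimension $s(2r-1)+2c$ we have $\cD_{\bP(L)}\simeq\cD^\hpd_{\bP(L^\perp)}$. If $s=1$, $r\in\{3,4\}$, and $L$ is general, then
\[
X=D_1(A)\cap\bP(L)\qquad\text{and}\qquad Y=D_{r-1}(A^\vee)\cap\bP(L^\perp)
\]
are smooth, derived equivalent Calabi--Yau varieties of dimension $2r-3$.
\end{corollary}

These linear sections come from unpublished work of Galkin, Kuznetsov and Movshev; see \cite[\S2.2]{GJ}. Gerhardus and Jockers \cite{GJ} obtained them as phases of gauge theories and predicted the duality. The varieties $D_{r-1}$ are those of Huneke and Ulrich \cite{HU}. For $(r,s)=(3,1)$ one gets the threefolds of degrees $33$ and $21$ in Miura's conjecture \cite{Miura}. Their derived equivalence was recently proved by Kapustka, Rampazzo and Samal \cite{KRS}, and we recover it by another method. We know of no earlier proof of Theorem~\ref{thm:pf}, or of the equivalence of the fivefolds.

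\begin{remark}
Earlier extensions of \eqref{eq:KP} treat joins inside one projective space \cite{JL}, \cite[Appendix B]{KP}, and cones with a linear vertex \cite{KPcones}. They all start from independent factors. Our method draws on the description of HPD by Landau--Ginzburg models \cite{BDFIK,Rennemo}, of which Proposition~\ref{prop:HPD} is a Koszul dual form for abstract categories. The Koszul duality used in \S\ref{ss:fourier} is standard; see \cite{AG,Preygel}, and \cite{MR} for Lemma~\ref{lem:linear}. The affine cone is a graded version of the categorical resolution in \cite{K08}.
\end{remark}

\subsection{Conventions}

We fix a quasi-compact separated scheme $S$. Linear categories are small idempotent-complete stable $\infty$-categories with an action of perfect complexes. Functors are derived, $\Hom$ denotes the mapping complex, and generation means thick generation.

To handle equivariance, we also work over stacks $S'$ which are quotients, by split tori, of towers of equivariant vector and projective bundles over $S$. These stacks are perfect, so tensor products of categories compute fiber products \cite{BZFN}. The definitions of \S\ref{ss:background} apply over them without change. We write $\cHom$ for the mapping object in $\mathrm{D_{qc}}(S')$.

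\subsection{Organization of the paper}

Section~\ref{s:conic} sets up affine cones and their Fourier transform. Section~\ref{s:main} proves Theorem~\ref{thm:main}. Section~\ref{s:lef} contains the criterion and the counterexample, and Section~\ref{s:app} the applications.

\section{Preliminaries on conic categories}\label{s:conic}

In \S\ref{ss:cones} we define affine cones and show how to recognize them. In \S\ref{ss:fourier} we construct the Fourier transform and determine its square.

Throughout, $V$ is a vector bundle of rank $N\geq1$ on $S'$. We put
\[
\cM=\Perf([V/\Gm]),\qquad\cM'=\Perf([V^\vee/\Gm]),\qquad\cG=\Perf(S'\times\mathrm B\Gm).
\]
Thus $\cM$ consists of the perfect graded modules over $\cO_V=\Sym V^\vee$. The grading shift $\tw1$ restricts to $\cO(H)$ on $\bP(V)$. We write $i$ for the zero section and $\cO_0$ for its structure sheaf.

\subsection{Affine cones}\label{ss:cones}

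\begin{definition}
A \emph{conic category} over $V$ is an $\cM$-module $\cC$. Its base change to $\bP(V)$ is denoted by $\bP(\cC)$. A \emph{center} of $\cC$ is an $S'$-linear thick subcategory $\cC_0$ whose twists generate $\cC$, such that $\cHom(C,D\tw d)=0$ for all $C,D\in\cC_0$ and $d<0$.
\end{definition}

Given a center, every object has a finite filtration with one factor in each $\cC_0\tw d$.

For $C,D\in\cC$, the sum $\cHom^\bullet(C,D)=\bigoplus_d\cHom(C,D\tw d)$ is a graded $\cO_V$-module. Its local cohomology along the zero section is the fiber of the restriction map
\begin{equation}\label{eq:res}
\cHom^\bullet(C,D)\to\bigoplus_d\cHom_{\bP(\cC)}(C,D(dH)).
\end{equation}
Suppose that $\cHom^\bullet(C,D)$ is a finite extension of modules $F\otimes\cO_V$ with $F$ in degrees at most $e$. Then \eqref{eq:res} is an isomorphism in degrees $d>e-N$.

Let $\cA$ be linear over an $S'$-stack $Y$, and let $E\subset V\otimes\cO_Y$ be a subbundle with projection $p\colon E\to Y$. Then
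\[
\cA_E=\cA\otimes_{\Perf(Y)}\Perf([E/\Gm])
\]
is a conic category over $V$, with center $p^*\cA$.

\begin{definition}
Let $\cA$ be a $\bP(V)$-linear category with a chosen $S'$-linear subcategory $\cA_0$. Its \emph{affine cone} $\bC(\cA)$ is the subcategory of $\cA_{\cO(-H)}$ generated by the twists of $p^*\cA_0$.
\end{definition}

\begin{lemma}\label{lem:recognition}
Let $\cC$ be a conic category with center $\cC_0$. Assume that \eqref{eq:res} is an isomorphism in degrees $d\geq0$ for all $C,D\in\cC_0$. Then $\cC$ is the affine cone of $\bP(\cC)$ with respect to the image of $\cC_0$.
\end{lemma}

\begin{proof}
Let $\Theta=[\mathbf A^1/\Gm]$, with grading shift $\{1\}$. Let $\mu\colon[V/\Gm]\times\Theta\to[V/\Gm]$ be scalar multiplication. Let $\cC'\subset\cC\otimes\Perf(\Theta)$ be generated by the objects $C\tw d\{d\}$ with $C\in\cC_0$ and $d\in\bZ$. Since $\mu^*\cO\tw1=\cO\tw1\{1\}$, the category $\cC'$ is an $\cM$-module through $\mu^*$.

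The mapping object from $C\tw a\{a\}$ to $D\tw b\{b\}$ is $\cHom(C\tw a,D\tw b)$ for $a\leq b$, and zero for $a>b$. Hence restriction to the open point of $\Theta$ is an $\cM$-linear equivalence $\cC'\simeq\cC$. By hypothesis, restriction to $\bP(V)\times\Theta=[\cO(-H)/\Gm]$ is also fully faithful on $\cC'$. Its image is the affine cone.
\end{proof}

\subsection{The Fourier transform}\label{ss:fourier}

Regard $\cG$ as an $\cM$-module through $i^*$, and set
\[
\sF(\cC)=\Fun_\cM(\cG,\cC).
\]
This is the category of $\cO_0$-modules in $\cC$. Let $\sU\colon\sF(\cC)\to\cC$ be the forgetful functor. Its left adjoint is $-\otimes\cO_0$.

The monoidal category $\sF(\cG)$ acts on $\sF(\cC)$ by composition. It consists of the graded modules over $\bigoplus_j\wedge^jV^\vee[j]$ that are perfect over $S'$. Filtering by degree shows that it is generated over $\cG$ by its unit. By \cite[\S4.8.5]{Lurie}, it is therefore the category of perfect modules over the $\mathbf E_2$-algebra of graded endomorphisms of the unit. This algebra is $\bigoplus_d\Sym^dV[-2d]$, with the $d$-th summand in degree $-d$.

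We now change the action of $\cG$ by the symmetric monoidal autoequivalence $\tw1\mapsto\tw{-1}[2]$, so that
\begin{equation}\label{eq:shear}
\sU(M\tw1)=(\sU M)\tw{-1}[2].
\end{equation}
The algebra becomes the sheaf $\Sym V$ in cohomological degree $0$, whose $\mathbf E_2$-structure is determined by its product. Hence $\sF(\cG)\simeq\cM'$ as monoidal categories. In this way $\sF(\cC)$ is a conic category over $V^\vee$, the \emph{Fourier transform} of $\cC$.

\begin{lemma}\label{lem:reduction}
Let $M,M'\in\sF(\cC)$.
\begin{enumerate}
\item After the regrading \eqref{eq:shear}, the functor $\sU$ induces an isomorphism
\[
\cHom^\bullet(M,M')\otimes_{\Sym V}\cO_{S'}\simeq\cHom^\bullet(\sU M,\sU M').
\]
\item If the right side vanishes in all degrees below some integer, then so does $\cHom^\bullet(M,M')$.
\end{enumerate}
\end{lemma}

\begin{proof}
The functor $\sU$ is composition with $i^*\colon\cM\to\cG$. Its right adjoint $\sU^!$ is composition with the left adjoint $i_!$ of $i^*$. Thus $\sU^!\sU$ is the action of the object $i^*i_!\in\cM'$. Taking $\cC=\cG$, we see that the graded module of maps from the unit to this object is $\cO_{S'}$. So this object is the structure sheaf of the zero section of $V^\vee$, which proves (1).

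Let $\mathfrak m\subset\cO_V$ be the ideal of the zero section. The normalized bar resolution of $M$ gives $\cHom^\bullet(M,M')$ a complete filtration with factors $\cHom^\bullet(\sU M\otimes\mathfrak m^{\otimes j},\sU M')$, $j\geq0$, up to cohomological shifts. Each $\mathfrak m^{\otimes j}$ has a finite resolution by vector bundles generated in nonnegative degrees. So each factor vanishes in the range in question, which proves (2).
\end{proof}

\begin{lemma}\label{lem:linear}
For $E\subset V\otimes\cO_Y$ and a $Y$-linear category $\cA$, there is an equivalence of conic categories $\sF(\cA_E)\simeq\cA_{E^\perp}$. Under it, $\sU$ sends the pullback of $A\in\cA$ to $i_*A$.
\end{lemma}

\begin{proof}
The algebra $\cO_E\otimes_{\cO_V}\cO_0$ is locally $\bigoplus_j\wedge^jE^\perp[j]$. An object $M$ of $\sF(\cA_E)$ is a graded module over it. The object $\sU M$ is a summand of $\sU M\otimes\cO_0$, so $M$ has finitely many nonzero graded components, all in $\cA$. Filtering by degree shows that $\sF(\cA_E)$ is generated by the twists of the modules $i_*A$.

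By the Koszul resolution, which is finite in each degree,
\[
\cHom^\bullet_{\sF(\cA_E)}(i_*A,i_*A')=\bigoplus_{d\geq0}\cHom(A,A'\otimes\Sym^d(V/E)),
\]
and $\Sym V$ acts through its quotient $\Sym(V/E)=\cO_{E^\perp}$. This proves the lemma for $\cA=\Perf(Y)$. Tensoring with $\cA$ then gives a functor $\cA_{E^\perp}\to\sF(\cA_E)$. It is fully faithful by the same formula, and its image contains the generators.
\end{proof}

Let $\cM^0\subset\cM$ consist of the objects supported on the zero section. The \emph{completion} of $\cC$ is $\widehat\cC=\Fun_\cM(\cM^0,\cC)$. We call $\cC$ \emph{complete} if $\cC\to\widehat\cC$ is an equivalence. A retract of a complete $\cM$-module is complete.

\begin{proposition}\label{prop:involution}
The category $\sF(\cC)$ is complete, and $\sF\sF(\cC)\simeq\widehat\cC$ naturally in $\cC$. Hence $\sF$ is an equivalence between complete conic categories over $V$ and over $V^\vee$.
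\end{proposition}

\begin{proof}
For degree reasons, any $\cG$-linear action of $\cM'$ on $\cG$ is the one given by the zero section. In particular $(\cM')^0\otimes_{\cM'}\cG\simeq\cG$, so $\sF(\cC)$ is complete by adjunction.

By Lemma~\ref{lem:reduction}(1), the evaluation functor $\sF(\cM)\otimes_{\cM'}\cG\to\cM$ is fully faithful. Its image is $\cM^0$. Adjunction gives
\begin{equation}\label{eq:bidual}
\Fun_{\cM'}(\sF(\cM),\sF(\cC))\simeq\widehat\cC.
\end{equation}
As $\sF(\cM)\simeq\cG$, the left side is $\sF\sF(\cC)$.

It remains to compare the two actions of $\cM$. They differ by a $\cG$-linear monoidal functor $\theta\colon\cM\to\Fun_{\cM'}(\cG,\cG)\simeq\cM$, which is determined by an endomorphism of $V$. For $\cC=\cM$, formula \eqref{eq:bidual} identifies $\theta$ with $\cM\to\widehat\cM$. This is fully faithful, because $\cO_V$ is complete as a graded module. So the endomorphism is invertible. It is compatible with base change and with automorphisms of $V$, so it is a scalar. Invertible scalars act trivially on $[V/\Gm]$.
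\end{proof}

\section{HPD for ruled joins}\label{s:main}

In \S\ref{ss:HPD} we show that HPD corresponds to the Fourier transform of affine cones. In \S\ref{ss:partial} we factor this transform and prove Theorem~\ref{thm:main}.

\subsection{The affine cone of the HPD category}\label{ss:HPD}

\begin{proposition}\label{prop:HPD}
Let $\cA$ be a moderate Lefschetz category over $\bP(V)$, relative to $S'$. Then $\cC=\bC(\cA)$ and $\cD=\bC(\cA^\hpd)$ are complete, and
\[
\sF(\cD)\simeq\cC,\qquad\sF(\cC)\simeq\cD.
\]
Under the first equivalence, $\cD_0$ is the unique center of $\cD$ such that
\begin{equation}\label{eq:dual-centers}
\cHom(D,(\sU C)\tw d)=0\qquad\text{for all }D\in\cD_0,\ C\in\cC_0,\ d\neq0.
\end{equation}
\end{proposition}

\begin{proof}
Put $E=\cO(-H)$, and let $\pi\colon E^\perp\to\bP(V)$ be the projection. Let $\delta$ be the embedding of $[E^\perp/\Gm]$ in $\bP(V)\times[V^\vee/\Gm]$. Its image is a divisor, and we have triangles
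\begin{equation}\label{eq:divisor}
G(-H)\tw{-1}\to G\to\delta_*\delta^*G.
\end{equation}

\emph{Step 1: an extension of $\cA^\hpd$ over the origin.}
For $1\leq k\leq j$ there are no maps from $\cA_j(jH)$ to $\cA_k((k-1)H)$. By \eqref{eq:divisor}, the functor $\delta^*$ is therefore fully faithful on each $\cA_j(jH)\otimes\cM'$ with $j\geq1$. The images $\cN_j$ are semiorthogonal and right admissible. We get an $\cM'$-linear decomposition
\begin{equation}\label{eq:affine-sod}
\cA_{E^\perp}=\langle\cD',\cN_1,\dots,\cN_{m-1}\rangle.
\end{equation}
By adjunction, $F$ lies in $\cD'$ exactly when all graded components of $\pi_*F$ lie in $\cA_0$. Restricting \eqref{eq:affine-sod} to $\bP(V^\vee)$ gives $\bP(\cD')=\cA^\hpd$.

\emph{Step 2: $\cD'\simeq\cD$.}
Let $\gamma^*$ be the projection onto $\cD'$. It kills $\pi^*\cA_j(jH)$ for $j\geq1$, so the twists of $\gamma^*\pi^*\cA_0$ generate $\cD'$.

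Say that an object of $\cA_{E^\perp}$ or of $\cA\otimes\cM'$ has \emph{width $e$} if it is generated by pullbacks from $\cA$ twisted by $\tw{-t}$ with $0\leq t\leq e$. By \eqref{eq:divisor}, $\delta_*$ increases width by at most one. Width is preserved by $\delta^*$, and by the right adjoint of the inclusion of $\cA_j(jH)\otimes\cM'$. So left mutation through $\cN_j$ increases width by at most one. As $\gamma^*$ is a composite of $m-1$ such mutations, $\delta_*\gamma^*\pi^*A$ has width $m$ for $A\in\cA_0$. For $A'\in\cA_0$, the module
\[
\cHom^\bullet(\gamma^*\pi^*A',\gamma^*\pi^*A)=\cHom^\bullet(A'\boxtimes\cO,\delta_*\gamma^*\pi^*A)
\]
is thus a finite extension of modules $F\otimes\Sym V$ with $F$ in degrees $0,\dots,m$. It follows that $\gamma^*\pi^*\cA_0$ generates a center. Since $m<N$, Lemma~\ref{lem:recognition} applies and gives $\cD'\simeq\bC(\cA^\hpd)$.

\emph{Step 3: the Fourier transform.}
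By Lemma~\ref{lem:linear}, $\sF(\cD)$ consists of the objects $C\in\cA_E$ with $\sU C\in\cD$. Any $C\in\cA_E$ has a finite filtration with factors $p^*A_d\tw d$. By the same lemma, the graded components of $\pi_*\sU C$ are shifts of the $A_d$. So $\sU C\in\cD$ if and only if all $A_d$ lie in $\cA_0$. This proves $\sF(\cD)\simeq\cC$.

In particular $\cC$ is complete. The category $\cD$ is complete as a retract of $\cA_{E^\perp}\simeq\sF(\cA_E)$. Proposition~\ref{prop:involution} now gives $\sF(\cC)\simeq\cD$.

\emph{Step 4: the centers.}
Condition \eqref{eq:dual-centers} holds because $\sU(p^*A)=i_*A$. For uniqueness, let $\cD_0$ be any center satisfying it. We show that every object $D$ with the vanishing in \eqref{eq:dual-centers} lies in $\cD_0$.

Let $D_e\tw e$ be a factor of $D$ with $e\neq0$. Then $\cHom(D_e,\sU C)=\cHom(D,(\sU C)\tw e)=0$ for $C\in\cC_0$. Together with \eqref{eq:dual-centers}, this shows that $D_e$ is left orthogonal to the image of $\sU$. Hence
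\[
\cHom(D_e,D_e)=\cHom(D_e,D_e\otimes\cO_0)=0,
\]
and $D_e=0$.
\end{proof}

\subsection{Partial duals and proof of the main theorem}\label{ss:partial}

Now let $V=\bigoplus V_i$ be a sum of nonzero vector bundles on $S$. A \emph{ruled conic category} is a $[V/T]$-linear category. It has twists $\tw u$ for $u\in\bZ^n$, where linear functions on $V_i$ have degree $e_i$. We write $|u|=\sum u_i$.

For nonempty $I$, put $V_I=\bigoplus_{i\in I}V_i$. Write $T=\Gm\times T'$, where the first factor rescales $V_I$ and fixes $V_{I^c}$. Then $[V/T]$ is the stack $[V_I/\Gm]$ over the base $S'=[V_{I^c}/T']$.

\begin{definition}
The \emph{partial dual} $\cC^{\hpd_I}$ is the Fourier transform of $\cC$ along $V_I$, relative to this base. A \emph{ruled Lefschetz category} is a Lefschetz category over $\bP(V)$ relative to the base $S\times\mathrm BT'$ obtained from $I=\{1,\dots,n\}$.
\end{definition}

Concretely, $\cC^{\hpd_I}$ is the category of modules in $\cC$ over the structure sheaf of $V_{I^c}\subset V$. Its twist $\tw{e_i}$ is the old $\tw{-e_i}[2]$ for $i\in I$, and is unchanged for $i\notin I$. So it is a ruled conic category over $V^I$, independent of $T'$. A ruled Lefschetz category pulls back to an ordinary one over $S$, and HPD commutes with this pullback.

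\begin{lemma}\label{lem:join}
For Lefschetz categories $\cA^i$ over $\bP(V_i)$, the categorical join is ruled, and
\[
\bC(\cJ(\cA^1,\cA^2))\simeq\bC(\cA^1)\otimes\bC(\cA^2).
\]
\end{lemma}

\begin{proof}
Let $E=\cO(-H_1)\oplus\cO(-H_2)$ on $\bP(V_1)\times\bP(V_2)$, and let $\rho$ be the projection from $\bP(E)$. By \cite[Theorem 3.21]{KP}, the categorical join is a Lefschetz subcategory of the base change of $\cA^1\otimes\cA^2$ to $\bP(E)$, with center $\rho^*(\cA^1_0\otimes\cA^2_0)$. Its Lefschetz components are all pulled back along $\rho$, so they have evident equivariant versions. Semiorthogonality and generation can be checked after forgetting the torus action. Hence the join is ruled.

The product $\bC(\cA^1)\otimes\bC(\cA^2)$ is the subcategory of $(\cA^1\otimes\cA^2)_E$ generated by the twists of the pullback of $\cA_0^1\otimes\cA_0^2$. So its projectivization is the join. Since $\rho_*\cO(dH)=\Sym^dE^\vee$ for $d\geq0$, Lemma~\ref{lem:recognition} applies.
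\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{thm:main}}]
Part (2) is Proposition~\ref{prop:HPD}, which also shows that $\cC$ is complete along $V$. An object supported at the origin is supported on $V_{I^c}$, so by adjunction $\cC$ is complete along every $V_I$. Proposition~\ref{prop:involution} gives $(\cC^{\hpd_I})^{\hpd_I}\simeq\cC$.

Now put $\cG_T=\Perf(S\times\mathrm BT)$ and $\cM_I=\Perf([V_I/T])$. For disjoint $I$ and $J$ we have $\cM_{I\cup J}=\cM_I\otimes_{\cG_T}\cM_J$. Therefore, for any ruled conic category $\cC'$,
\[
\Fun_{\cM_J}(\cG_T,\Fun_{\cM_I}(\cG_T,\cC'))\simeq\Fun_{\cM_{I\cup J}}(\cG_T,\cC').
\]
This respects the actions by composition, through the isomorphism $\Sym V_I\otimes\Sym V_J=\Sym V_{I\cup J}$. So $\hpd_{I\cup J}$ is the composite of $\hpd_I$ and $\hpd_J$ in either order. This proves (1). Part (3) follows from (1) and from (2) applied to $\cB$.

For (4), let $\cC'$ be any conic category over $V_2$. Apply Proposition~\ref{prop:HPD} to the Lefschetz category $\cA^1\otimes\cC'$ over the base $[V_2/\Gm]$. It shows that $\hpd_{\{1\}}$ exchanges $\bC(\cA^1)\otimes\cC'$ and $\bC((\cA^1)^\hpd)\otimes\cC'$. Now take $\cC'=\bC(\cA^2)$ and use Lemma~\ref{lem:join}.
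\end{proof}

\begin{corollary}[{\cite[Theorem 4.1]{KP}}]\label{cor:KP}
For right strong, moderate $\cA^1$ and $\cA^2$ there is a Lefschetz equivalence \eqref{eq:KP}.
\end{corollary}

\begin{proof}
Let $\cD$ and $\cD'$ be the affine cones of the left and right sides. Both are complete. By the proof above, both have Fourier transform $\bC(\cA^1)\otimes\bC(\cA^2)$. By Proposition~\ref{prop:involution}, this identification comes from an equivalence $\cD\simeq\cD'$, which therefore commutes with $\sU$.

For $\cD'$, the functor $\sU$ is the tensor product of the corresponding functors for the two factors. So the center of $\cD'$ satisfies \eqref{eq:dual-centers}, and hence corresponds to the center of $\cD$. Now restrict to $\bP(V^\vee)$.
\end{proof}

\section{The Lefschetz structure of a partial dual}\label{s:lef}

From now on $S$ is the spectrum of a field $\bk$. In \S\ref{ss:CY} we introduce a Calabi--Yau condition that is preserved by partial duality. We prove the criterion in \S\ref{ss:criterion} and give the counterexample in \S\ref{ss:counter}.

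\subsection{Calabi--Yau cones}\label{ss:CY}

Put $N_i=\dim V_i$ and $\mathbf N=(N_1,\dots,N_n)$. For objects of a ruled conic category, write
\[
\Hom^\bullet(C,D)=\bigoplus_{u\in\bZ^n}\Hom(C,D\tw u),\qquad \bHom(C,D)=\Hom^\bullet(C,D)\otimes_{\cO_V}\bk.
\]

\begin{definition}
A ruled conic category is \emph{numerically Calabi--Yau} of index $\ell\in\bZ^n$ and codimension $\kappa$ if every $\Hom^\bullet(C,D)$ is perfect over $\cO_V$ and, for all $j$ and $u$,
\begin{equation}\label{eq:CY}
\dim H^j\bHom(C,D)_u=\dim H^{-\kappa-j}\bHom(D,C)_{\mathbf N-\ell-u}.
\end{equation}
\end{definition}

Note that $\bHom(C,D)$ is the space of generators of the minimal free resolution of $\Hom^\bullet(C,D)$.

\begin{lemma}\label{lem:CY}
If $\cC$ is numerically Calabi--Yau, then so is $\cC^{\hpd_I}$. Its index is obtained by replacing $\ell_i$ with $N_i-\ell_i$ for $i\in I$. Its codimension is $\kappa+\sum_{i\in I}(2\ell_i-N_i)$.
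\end{lemma}

\begin{proof}
Let $M,M'\in\cC^{\hpd_I}$. The $\cO_V$-module $\Hom^\bullet(\sU M,\sU M')$ is perfect and is pushed forward from $V_{I^c}$. So it is perfect over $\cO_{V_{I^c}}$. By Lemma~\ref{lem:reduction} and the graded Nakayama lemma, $\Hom^\bullet(M,M')$ is perfect.

Let $h_{M,M'}(z,t)$ be the Poincar\'e polynomial of $\bHom(M,M')$ before regrading, where $z$ records the cohomological degree. By Lemma~\ref{lem:reduction}(1), the Poincar\'e polynomial of $\bHom(\sU M,\sU M')$ is
\[
h_{M,M'}(z,t)\prod_{i\in I}(1+z^{-1}t_i)^{N_i}.
\]
Cancelling the product in \eqref{eq:CY} gives
\[
h_{M,M'}(z,t)=z^{-\kappa}t^{\mathbf N-\ell}\prod_{i\in I}(zt_i^{-1})^{N_i}\cdot h_{M',M}(z^{-1},t^{-1}).
\]
The regrading substitutes $z^2t_i^{-1}$ for $t_i$ when $i\in I$. This yields the stated formulas.
\end{proof}

\subsection{A criterion}\label{ss:criterion}

Let $(F_j)_{j\in J}$ be a finite family of objects. We call the twists $F_j\tw u$ its \emph{members}. The family is \emph{directed} if its members form an exceptional collection in some total order. In that case, each object they generate has a finite filtration whose factors are tensor products of distinct members with perfect complexes of vector spaces. We call these complexes the \emph{multiplicities}.

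A directed generating family is \emph{regular} if each member $F$ has a dual $F^\dagger$. This means that $\Hom(F^\dagger,F)=\bk$ and $\Hom(F^\dagger,F')=0$ for all other members $F'$. The multiplicity of $F$ in an object $C$ is then $\Hom(F^\dagger,C)$. The first member that occurs in $F^\dagger$ receives a nonzero map from it. So this member is $F$, and it occurs once.

A \emph{height} is a function $\hgt(F_j\tw u)=|u|+w_j$ with $w_j\in\mathbf Q$. The family is \emph{positive} for a height if its members are exceptional and
\[
\Hom(F,F')=0\qquad\text{for distinct members with }\hgt F\geq\hgt F'.
\]

\begin{lemma}\label{lem:positive}
Let $\cC$ be numerically Calabi--Yau of index $\ell$, with $m=|\ell|>0$. Suppose it has a positive regular generating family $(F_j)_{j\in J}$. Then $\cC$ is the affine cone of a rectangular ruled Lefschetz category of length $m$. The underlying category is smooth and proper, and its center has a full exceptional collection indexed by $J$.
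\end{lemma}

\begin{proof}
After twisting we may assume $0\leq w_j<1$. The members $F_j\tw u$ with $|u|=0$ generate a center $\cC_0$. By \eqref{eq:CY}, $\bHom(F_i,F_j)$ lies in total degrees $0,\dots,|\mathbf N|-m$. So \eqref{eq:res} is an isomorphism in degrees $d>-m$. Hence Lemma~\ref{lem:recognition} applies, and any $m$ consecutive twists of $\cC_0$ are semiorthogonal in $\bP(\cC)$. It remains to show that they generate.

The graded endomorphism algebra of $F_j^\dagger$ is finite-dimensional, so $F_j^\dagger$ vanishes in $\bP(\cC)$. It is built from $F_j$ and members of greater height. If $F_i\tw u$ is one of greatest height, then $\Hom(F_i\tw u,F_j^\dagger)\neq0$. But $\bHom(F_j^\dagger,F_i)$ lies in total degrees at most $|\mathbf N|$, so $\bHom(F_i,F_j^\dagger)$ lies in total degrees at least $-m$. Thus $|u|\leq m$.

By descending induction on height, $\cC_0\subset\langle\cC_0(H),\dots,\cC_0(mH)\rangle$ in $\bP(\cC)$. Iterating, the right side contains $\cC_0(dH)$ for all $d\leq m$. By the Koszul complex on $\bP(V)$, it contains all twists.
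\end{proof}

The natural directed family on a partial dual is ordered lexicographically, and need not be positive. The next result deals with this. The lifting of objects in its proof follows Orlov \cite{Orlov}.

\begin{theorem}\label{thm:criterion}
Let $\cC$ be numerically Calabi--Yau of index $\ell$, with $|\ell|>0$. Let $(F_j)_{j\in J}$ be a regular directed generating family. Suppose there are a height and a partition $J=J'\sqcup J''$ such that:
\begin{enumerate}
\item the family $(F_j)_{j\in J'}$ is positive;
\item $\Hom(F^\dagger,G^\dagger)=0$ for distinct members $F,G$ of $(F_j)_{j\in J''}$ with $\hgt F\leq\hgt G$.
\end{enumerate}
Then the conclusion of Lemma~\textup{\ref{lem:positive}} holds.
\end{theorem}

\begin{proof}
Adding a constant to the heights on $J''$, we may assume that they never equal heights on $J'$. Let $\cE$ be generated by the members indexed by $J'$, and put $\cQ=\cC/\cE$. By (1), each $a\in\mathbf Q$ gives a decomposition $\cE=\langle\cE_{\leq a},\cE_{>a}\rangle$ by height. We have
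\begin{equation}\label{eq:quotient}
\Hom_\cC(C,D)\simeq\Hom_\cQ(C,D)\qquad\text{if }\Hom(C,\cE_{\leq a})=0=\Hom(\cE_{>a},D).
\end{equation}
Indeed, $\Hom_\cQ(C,D)$ is the colimit of $\Hom(C,\mathrm{Cone}(E\to D))$ over $E\in\cE$, and the maps with $E\in\cE_{\leq a}$ are cofinal.

\emph{Step 1: the members indexed by $J''$ are positive in $\cQ$.}
The modules $\Hom^\bullet$ are bounded below in total degree. So \eqref{eq:quotient} gives $\Hom_\cQ(F,G)=0$ when $\hgt F-\hgt G$ is large. By (2), the image of $F^\dagger$ in $\cQ$ is built from one copy of $F$ and members of greater height. Descending induction on $\hgt F-\hgt G\geq0$ now gives
\[
\Hom_\cQ(F,G)=\Hom_\cQ(F^\dagger,G)=\Hom_\cC(F^\dagger,G).
\]
The second equality holds because $F^\dagger\in{}^\perp\cE$. The last space is $\bk$ if $F=G$, and zero otherwise.

\emph{Step 2: lifting.}
Fix $j\in J''$. Only finitely many members of $\cE_{>w_j}$ map nontrivially to $F_j$. Left mutate $F_j$ through those of greatest height, and repeat. Heights form a discrete set, so after finitely many steps the object is right orthogonal to $\cE_{>w_j}$. Next right mutate it through members of $\cE_{\leq w_j}$, in order of increasing height. By (1), this preserves the orthogonality already obtained. We get an object $F_j'$, isomorphic to $F_j$ in $\cQ$, with
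\[
\Hom(F_j',\cE_{\leq w_j})=0=\Hom(\cE_{>w_j},F_j').
\]
Put $F'_j=F_j$ for $j\in J'$. The new family generates $\cC$, and it is positive by \eqref{eq:quotient} and Step 1.

\emph{Step 3: regularity.}
Let $\phi\colon\cC\to\Perf(\bk)$ be an exact functor which is nonzero on only finitely many old members. We claim that $\phi$ is corepresentable. If $F$ is the last of these members, then $\phi(F^\dagger)=\phi(F)$. The Yoneda lemma gives a map $\Hom(F^\dagger,-)\otimes\phi(F)\to\phi$ which is an isomorphism on $F$. Its cone is nonzero on fewer members, so the claim follows by induction.

The claim applies to the multiplicity functor of each new member. So the new family is regular, and Lemma~\ref{lem:positive} applies to it.
\end{proof}

\subsection{A counterexample}\label{ss:counter}

\begin{theorem}\label{thm:counter}
If $N_1,N_2\geq2$, there is a smooth, proper, moderate, rectangular ruled Lefschetz category $\cA$ over $\bP(V_1\oplus V_2)$ such that $\bC(\cA)^{\hpd_{\{2\}}}$ has no center.
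\end{theorem}

\begin{proof}
We use the hermitian form of Hambleton and Teichner \cite{HT,FHMT}, which is based on a matrix of Quebbemann. In $2\times2$ blocks it is
\[
L(t)=\begin{pmatrix}\frac12(1+M^2)&M\\M&2\end{pmatrix},\qquad M=\begin{pmatrix}1+f&f\\f&1+f\end{pmatrix},\qquad f=t+t^{-1}.
\]
It lies in $\mathrm{SL}_4(\bZ[f])$, which is generated by elementary matrices \cite{Suslin}. So we can write $L(t)=\prod_k(1\pm t^{a_k}e_{i_kj_k})$ with $i_k\neq j_k$.

We realize $L$ as an Euler form, in the manner of \cite{Orlov2}. Take a quiver with four vertices and arrows $\alpha_k\colon i_k\to j_k$. Give $\alpha_k$ weight $a_k$, and cohomological degree $0$ or $1$ according to its sign. Let $B$ be the path algebra modulo the relations $\alpha_k\alpha_l=0$ for $k\geq l$. The paths with increasing indices form a basis, so $B$ is finite-dimensional with graded Euler matrix $L(t)$. Its Koszul bimodule resolution is indexed by the paths with decreasing indices. This resolution is finite, so $B$ is smooth.

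Choose $0\neq W_i\subsetneq V_i$, and let $\cA=\Perf(B)\otimes\Perf(\bP(W_1\oplus W_2))$, with center $\Perf(B)$. Make it ruled by placing weight $a$ of $B$ in degree $(a,-a)$. As $B$ is smooth and proper, tensoring with its category of modules commutes with $\Fun$. By Lemma~\ref{lem:linear}, the partial dual is the category of perfect graded modules over $B\otimes\cO_{W_1\oplus W_2^\perp}$. Here weight $a$ has degree $(a,a)$, and cohomological degrees have changed by even numbers.

Suppose there is a center, and pass to the grading by total degree. By the bimodule resolution, $K_0$ is generated over $\Lambda=\bZ[t^{\pm1}]$ by the four projective modules. Their Euler matrix is $L(t^2)/(1-t)^w$, where $w=\dim(W_1\oplus W_2^\perp)$, so they form a basis. The center gives $K_0=K_0(\cC_0)\otimes\Lambda$. In a basis of $K_0(\cC_0)$, the form $L(t^2)$ involves no negative powers of $t$. Being hermitian, it is then constant.

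Now set $f=t^2+t^{-2}$ and $z_i=2v_{i+2}+v_i+f(v_1+v_2)$ for $v\in\Lambda^4$. The form satisfies
\[
2L(v,v)=v_1\bar v_1+v_2\bar v_2+z_1\bar z_1+z_2\bar z_2.
\]
So the constant form is positive definite, unimodular, and of rank $4$, hence standard. Thus the vectors with $L(v,v)=1$ span $\Lambda^4$. For such a vector, the squares of the coefficients of $v_1,v_2,z_1,z_2$ sum to $2$. If $v_1\not\equiv v_2\pmod 2$, then each $z_i+v_i$ has at least two odd coefficients, and this sum is at least $4$. So all these vectors satisfy $v_1\equiv v_2\pmod2$, and they cannot span.
\end{proof}

\section{Applications}\label{s:app}

In this section $\bk$ is algebraically closed of characteristic $0$. We set up the Pfaffian cone in \S\ref{ss:pf} and check the criterion in \S\ref{ss:pf-lef}. In \S\ref{ss:pf-geom} we relate its partial duals to the varieties $D_s$.

\subsection{The Pfaffian cone}\label{ss:pf}

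Fix $s+c=r$ and $\dim A=2r$. Put $V_1=\wedge^2A$ and $V_2=A$. Let $Q$ be the standard representation of $G=\mathrm{Sp}_{2s}$, and let
\[
P=\bk[x,y]=\Sym(A^\vee\otimes Q)\otimes\Sym Q.
\]
We write $(p,q)$ for the bidegree in $(x,y)$. The invariants $\omega_{ab}=\langle x_a,x_b\rangle$ and $v_a=\langle x_a,y\rangle$ serve as coordinates on $V_1$ and $V_2$. They identify $P^G$ with the coordinate ring of the locus of rank at most $2s$ in $V=\wedge^2(A\oplus\bk)$.

Let $J$ be the set of the $\binom rs$ partitions $\alpha$ with at most $s$ rows and $\alpha_1\leq c$. An irreducible representation $Q_\alpha$ has $\alpha\in J$ exactly when all its weights have coordinates in $[-c,c]$. Put
\[
R=\bigoplus_{\alpha,\beta\in J}(\Hom(Q_\alpha,Q_\beta)\otimes P)^G.
\]
By \v Spenko and Van den Bergh \cite[Theorem 1.6.4 and \S6]{SVdB}, $R$ is a noncommutative crepant resolution of the normal Gorenstein ring $P^G$. That is, it is the endomorphism ring of a reflexive module, it is maximal Cohen--Macaulay, and it has finite global dimension.

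Let $\cC$ be the category of bigraded $G$-equivariant complexes over $P$ generated by the modules
\[
P_\alpha(p,q)=Q_\alpha\otimes P(p,q),\qquad \alpha\in J,\quad p+q\equiv|\alpha|\pmod 2.
\]
It is a ruled conic category, with $\tw{e_1}=(2,0)$ and $\tw{e_2}=(1,1)$. Taking the multiplicity spaces of the $Q_\alpha$, $\alpha\in J$, identifies it with the bounded derived category of finitely generated bigraded $R$-modules of the same parity. We suppress the parity condition from the notation. Duality over $P$ preserves $\cC$, and we denote it by $(-)^\vee$.

The canonical module of $P^G$ is generated in bidegree $(4rs,2s)$, the sum of the bidegrees of the variables; see \cite[\S4.1]{SVdB}. The trace pairing makes $R$ self-dual over $P^G$. By Grothendieck duality, $\cC$ is numerically Calabi--Yau of index $(s(2r-1),2s)$ and codimension $\binom{2c+1}2$. Lemma~\ref{lem:CY} gives the following.
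\begin{equation}\label{eq:table}
\begin{array}{c|c|c|c}
&\text{coordinates}&\text{index}&\text{codimension}\\\hline
\cC^{\hpd_{\{2\}}}&(\omega,\xi)\in\wedge^2A\oplus A^\vee&(s(2r-1),2c)&\binom{2c}2+2s\\
\cC^{\hpd_{\{1\}}}&(\eta,v)\in\wedge^2A^\vee\oplus A&(c(2r-1),2s)&\binom{2s}2+2c
\end{array}
\end{equation}

The family $(P_\alpha)$ is positive for the height $(p+q)/2$. The duals of the simple $R$-modules make it regular. By Lemma~\ref{lem:positive}, $\cC$ is the affine cone of a ruled Lefschetz category of length $s(2r+1)<\dim V$. So Theorem~\ref{thm:main} applies to it.

Let $R_0\subset R$ be the part with $q=0$. It has finite global dimension, as one sees by taking the part with $q=0$ of a projective resolution over $R$. Let $\Delta_\alpha$ and $S_\alpha$ be its indecomposable projective and simple graded modules. We regard $\Delta_\alpha$ as an $R$-module through $R\to R_0$, and we put
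\[
X_\alpha=R\otimes_{R_0}S_\alpha\in\cC.
\]

\begin{lemma}\label{lem:X}
If $\beta_1=c$, then $X_\beta$ is a module, and it is free over $\cO_{V_2}$ on generators of bidegrees $(0,q)$ with $0\leq q\leq2c$.
\end{lemma}

\begin{proof}
Write $\beta+d$ for the partition obtained by adding $d$ boxes to the first row. Cartan multiplication makes
\[
\bigoplus_{d\geq0}\Sym^dA^\vee\otimes Q_{\beta+d}\otimes\bk[y]
\]
an equivariant $P$-module. Let $X'$ be the corresponding $R$-module. Its $\gamma$-component in bidegree $(d,q)$ is $\Sym^dA^\vee\otimes m_{d,q}$, where
\[
m_{d,q}=\Hom_G(Q_\gamma,Q_{\beta+d}\otimes\Sym^qQ).
\]
A coordinate $a\in A^\vee$ on $V_2$ acts as $a\otimes\theta$. Here $\theta\colon m_{d,q}\to m_{d+1,q+1}$ is multiplication by the invariant in $Q\otimes Q$. It is injective, since the sum of all irreducible representations is a domain under Cartan multiplication.

By Sundaram's symplectic Pieri rule (see \cite{Okada}), $\dim m_{d,q}$ is the number of partitions $\nu$ for which $(\beta+d)/\nu$ and $\gamma/\nu$ are horizontal strips of total size $q$. Any such $\nu$ has $\nu_1\leq\gamma_1\leq c=\beta_1$. Hence $\dim m_{d,q}=\dim m_{0,q-d}$, and $\theta$ is bijective. Also $m_{0,q}=0$ for $q>2c$. So $X'$ has the stated properties, and its part with $q=0$ is $S_\beta$.

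Let $C$ be the cone of the resulting map $X_\beta\to X'$. It lies in degrees $q\geq1$, so it is built from projective modules generated in degrees $q\geq1$. By \eqref{eq:CY}, $R\otimes_{\cO_V}\bk$ lies in degrees $q\leq N_2-\ell_2=2c$. The same bound therefore holds for $\bHom(P_\gamma,X_\beta)$. It holds for $X'$ by the above, and hence for $C$. By \eqref{eq:CY} again, $\Hom^\bullet(C,P_\gamma)$ lies in degrees $q\geq0$. Therefore $\Hom^\bullet(C,C)$ lies in degrees $q\geq1$, and $C=0$.
\end{proof}

\subsection{The Lefschetz decomposition}\label{ss:pf-lef}

\begin{proposition}\label{prop:pf-lef}
The family $(\Delta_\alpha)_{\alpha\in J}$ in $\cC^{\hpd_{\{2\}}}$ satisfies the hypotheses of Theorem~\textup{\ref{thm:criterion}}.
\end{proposition}

\begin{proof}
The objects of $\cC^{\hpd_{\{2\}}}$ are the dg modules over $R\otimes_{\cO_{V_2}}\bk$ with finitely generated cohomology. This algebra lies in degrees $q\geq0$, and its part with $q=0$ is $R_0$. Filtering by $q$ shows that the $\Delta_\alpha$ generate. It also shows that maps between them have $q\leq0$, and that those with $q=0$ are the maps over $R_0$. So the family is directed by the lexicographic order on $(-q,p)$. It is regular, with $\Delta_\alpha^\dagger=X_\alpha^\vee\otimes_{\cO_{V_2}}\bk$, because
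\[
\Hom_R^\bullet(X_\alpha^\vee,\Delta_\beta)=\Hom^\bullet_{R_0}(\Delta_\beta,S_\alpha).
\]

Give $\Delta_\alpha(p,q)$ the height $(p-3q)/2$. This is a height, since the new twists $\tw{e_1}$ and $\tw{e_2}$ are the bidegree shifts $(2,0)$ and $(-1,-1)$. Let $J'$ consist of the $\alpha$ with $\alpha_1<c$, and $J''$ of those with $\alpha_1=c$.

For $\alpha\in J'$, every summand of $\wedge^eQ\otimes Q_\alpha$ is indexed by $J$. So the Koszul complex of $y$ gives a projective resolution of $\Delta_\alpha$ over $R$. Hence $\Hom_R^\bullet(\Delta_\alpha,\Delta_\beta)$ lies in bidegrees with $p\geq0$ and $q\leq0$, and only scalars occur in bidegree $(0,0)$. The coordinates $\xi$ raise height by one. So Lemma~\ref{lem:reduction} and Nakayama's lemma give condition (1).

For $\alpha,\beta\in J''$, adjunction and duality give
\[
\Hom^\bullet(\Delta_\alpha^\dagger,\Delta_\beta^\dagger)=\Hom^\bullet_{R_0}(S_\beta,X_\alpha\otimes_{\cO_{V_2}}\bk).
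\]
By Lemma~\ref{lem:X}, this lies in bidegrees with $p\leq0$ and $q\geq0$, and only scalars occur in bidegree $(0,0)$. This is condition (2).
\end{proof}

\subsection{Skew forms with a kernel vector}\label{ss:pf-geom}

The affine cone $\widehat D_s(A)$ over $D_s(A)$ is the image of the vector bundle $\wedge^2\mathcal U\oplus\mathcal U^\perp$ on $\mathrm{Gr}(2s,A)$. So it is irreducible, and its codimension is $\binom{2c}2+2s$. Let $\mathfrak a_s$ be the ideal generated by the entries of $\omega(\xi,-)$ and the minors of $\omega$ of size $2s+1$. It defines $\widehat D_s(A)$ as a set, and as a scheme where $\rank\omega=2s$.

From now on let $\beta=(c,\dots,c)$ be the largest partition in $J$. Put $\bar R_0=R_0\otimes_{\cO_{V_1}}\bk$. Each $S_\gamma$ is an $\bar R_0$-module, so each $X_\gamma$ is an object of $\cC^{\hpd_{\{1\}}}$. The use of Cohen--Macaulayness in the next proof is modeled on the treatment of Pfaffians by Rennemo and Segal \cite{RS}.

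\begin{proposition}\label{prop:End}
\leavevmode
\begin{enumerate}
\item The graded endomorphism algebra of $\Delta_\varnothing$ in $\cC^{\hpd_{\{2\}}}$ is the coordinate ring of $\widehat D_s(A)$. Its twists generate over the open set $\rank\omega\geq2s$.
\item The graded endomorphism algebra of $X_\beta$ in $\cC^{\hpd_{\{1\}}}$ is the coordinate ring of $\widehat D_c(A^\vee)$. Its twists generate over the open set $\rank\eta\geq2c$.
\end{enumerate}
\end{proposition}

\begin{proof}
\emph{Step 1: reduction.}
Let $E$ be one of the two algebras, and let $\mathfrak a$ be $\mathfrak a_s$ or $\mathfrak a_c$ accordingly. To compute $E$, it is enough to show that it has no positive cohomology and that $H^0E$ is generated by $1$ over the polynomial ring, with $\mathfrak a\cdot1=0$.

Indeed, by \eqref{eq:CY} the minimal free resolution of $E$ then lies in degrees $[-\kappa,0]$. By \eqref{eq:table}, $\kappa$ is the codimension of $\mathfrak a$. All the cohomology of $E$ is killed by $\mathfrak a$. By the acyclicity lemma, $E=H^0E$ is Cohen--Macaulay of codimension $\kappa$. It is generically reduced, hence reduced, and so it is the required ring.

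\emph{Step 2: the bilinear equations.}
The category $\cC^{\hpd_I}$ is a full subcategory of the equivariant coherent complexes on the derived zero fiber of the map $\mathrm{Spec}\,P\to V_I$. The coordinates on $V_I^\vee$ act by the usual cohomology operators. These satisfy the linear relations given by the Jacobian matrix of the map \cite[\S2.3 and \S5]{AG}.

For $I=\{2\}$, differentiating in $y$ gives $\sum_a\xi^ax_a=0$. Pairing with $x_b$ gives $\omega(\xi,-)=0$. For $I=\{1\}$, differentiating in $x_a$ gives $\sum_b\eta^{ab}x_b=0$. Pairing with $y$ gives $\eta(v,-)=0$.

\emph{Step 3: proof of \textup{(1)}.}
By Lemma~\ref{lem:reduction}, the reduction of $E$ modulo $\xi$ is computed by the Koszul complex of $y$. Its $e$-th term has $q=-e$, so it has cohomological degree $-e$ after regrading. The term with $e=0$ is $\bk[x]^G$, which is also the part of $E$ with $q=0$. This ring is generated by the $\omega_{ab}$, and the minors of size $2s+1$ vanish in it. So Step 1 applies.

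Over $\rank\omega\geq2s$ the group $G$ acts freely on $\mathrm{Spec}\,\bk[x]$. So there each $\Delta_\alpha$ is locally a summand of a sum of twists of $\Delta_\varnothing$. This proves (1).

\emph{Step 4: a Clifford module.}
In the normalized bar complex computing $\Ext^j_{\bar R_0}(S_\gamma,S_{\gamma'})$, every cochain has $j+p\leq0$. Let $\Pi=\bigoplus_{\gamma,\gamma'\in J}\Pi_{\gamma\gamma'}$ be the subalgebra of classes with $j+p=0$.

The $\omega_{ab}$ are quadrics, so the Ext algebra of $\bk$ over $\bk[x]\otimes_{\cO_{V_1}}\bk$ is a Clifford algebra $\mathrm{Cl}$ over $\bk[\eta]$. It has generators $\psi(a,e)$, bilinear in $a\in A$ and $e\in Q$, with
\[
\psi(a,e)\psi(b,e')+\psi(b,e')\psi(a,e)=\eta(a,b)\langle e,e'\rangle.
\]
Taking the multiplicity spaces indexed by $J$ gives a $\bk[\eta]$-linear homomorphism
\[
\bigoplus_{\gamma,\gamma'}(\Hom(Q_\gamma,Q_{\gamma'})\otimes\mathrm{Cl})^G\to\Pi,
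\]
where the sum is over all irreducible representations. It kills the idempotents outside $J$. It is surjective, because restriction of bar cochains is surjective and every cochain with $j+p=0$ is closed. Thus each $\Pi$-module corresponds to an equivariant $\mathrm{Cl}$-module whose weights have coordinates in $[-c,c]$.

Let $M$ correspond to the projective $\Pi$-module at $\beta$. It is generated under $\mathrm{Cl}$ and $G$ by a vector $m_0$ of weight $(c,\dots,c)$, and this weight space of $M$ is $\Pi_{\beta\beta}$. Grade the Lie superalgebra $\mathfrak{sp}_{2s}\oplus(A\otimes Q)\oplus\wedge^2A$ by the sum $h$ of the coordinates of a weight. Its positive part kills $m_0$. Its part of degree zero is $\mathfrak{gl}_s\oplus\wedge^2A$, and $\mathfrak{gl}_s$ preserves the line through $m_0$. By the Poincar\'e--Birkhoff--Witt theorem,
\[
\Pi_{\beta\beta}=\bk[\eta]\,m_0.
\]
Let $e_\pm\in Q$ have weights $(\pm1,0,\dots,0)$ and pairing $1$. For $k=2c+1$, the vector $\psi(a_1,e_-)\cdots\psi(a_k,e_-)m_0$ has first weight coordinate $-c-1$, so it is zero. Applying $\psi(b_1,e_+)\cdots\psi(b_k,e_+)$ gives $\det(\eta(a_i,b_j))\,m_0=0$. So the minors of size $2c+1$ kill $\Pi_{\beta\beta}$.

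\emph{Step 5: proof of \textup{(2)}.}
By adjunction, the reduction of $E$ modulo $v$ is
\[
\Hom^\bullet_{\bar R_0}(S_\beta,X_\beta\otimes_{\cO_{V_2}}\bk).
\]
By Lemma~\ref{lem:X}, the second argument is a sum of simple modules in bidegrees $(0,q)$ with $q\geq0$, and its part with $q=0$ is $S_\beta$. After regrading, a class in $\Ext^j$ has cohomological degree $j+p-q$, which is at most $-q$. So there is no positive cohomology, and $H^0$ of the reduction is $\Pi_{\beta\beta}$. This is also the part of $H^0E$ with $q=0$. By Steps 2 and 4, Step 1 applies.

For generation, filter $\cC$ by the degree $q$ of the projective generators. This semiorthogonal decomposition is linear over $[V_1/\Gm]$, so it induces one of $\cC^{\hpd_{\{1\}}}$. The components are the categories of $\bar R_0$-modules with finite-dimensional cohomology. Hence the twists of the $X_\gamma$ generate.

It now suffices to show that the quotient of $\Pi$ by the ideal generated by the idempotent at $\beta$ is supported on $\rank\eta<2c$. For then, away from this locus, each $X_\gamma$ is locally a summand of a sum of shifted twists of $X_\beta$. The quotient is finite over $\bk[\eta]$. A nonzero fiber at $\eta$ gives a nonzero equivariant module over $\mathrm{Cl}_\eta$ on which $|h|<cs$. Choose a weight vector in it with maximal $h$.

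Suppose $\rank\eta\geq2c$. Choose a subspace $A'\subset A$ of dimension $2c$ on which $\eta$ is nondegenerate, and let $Q_-\subset Q$ be the part with $h=-1$. Apply to our vector the product of the $2cs$ operators in a basis of $A'\otimes Q_-$. The result is nonzero, by the same determinant formula as in Step 4. It has $h<-cs$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{thm:pf}}]
By Proposition~\ref{prop:pf-lef}, Theorem~\ref{thm:criterion}, and \eqref{eq:table}, we have $\cC^{\hpd_{\{2\}}}\simeq\bC(\cD)$ for a rectangular Lefschetz category $\cD$ with the stated length and center. It is moderate, since its length is less than $r(2r+1)$ by $c(2r-1)+2s$. Theorem~\ref{thm:main}(3) gives $\cC^{\hpd_{\{1\}}}\simeq\bC(\cD^\hpd)$.

By Proposition~\ref{prop:End}, the objects $\Delta_\varnothing$ and $X_\beta$ define fully faithful linear functors from the perfect graded complexes on $\widehat D_s(A)$ and $\widehat D_c(A^\vee)$. These are equivalences over the stated open sets. Base change to the projective spaces finishes the proof.
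\end{proof}

\begin{proof}[Proof of Corollary~\textup{\ref{cor:CY}}]
The first claim is \eqref{eq:sections}. By Proposition~\ref{prop:End} and \eqref{eq:CY}, the varieties $D_s(A)$ and $D_c(A^\vee)$ are arithmetically Gorenstein, with canonical sheaves $\cO(-|\ell|)$ for the indices $\ell$ in \eqref{eq:table}. So their general sections $X$ and $Y$ are connected of dimension $2r-3$, with trivial canonical sheaf and no intermediate cohomology of the structure sheaf.

The variety $D_1(A)$ is smooth where $\omega\neq0$. The locus $\omega=0$ has dimension $2r-1$, so it misses a general $\bP(L)$ of codimension $4r-3$. Thus $X$ is smooth, and $\cD_{\bP(L)}\simeq\Perf(X)$.

The cone $\widehat D_{r-1}(A^\vee)$ is a vector bundle over $\{v\neq0\}$, and also over the smooth locus $\{\rank\eta=2r-2\}$ of the Pfaffian hypersurface. So it can be singular only where $v=0$ and $\rank\eta\leq2r-4$. This locus has codimension $2r+6$ in the ambient space, and $2r+6>4r-4=\dim\bP(L^\perp)$ for $r\leq4$. Thus $Y$ is smooth.

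Theorem~\ref{thm:pf} now gives a fully faithful functor
\[
\Perf(Y)\to\cD^\hpd_{\bP(L^\perp)}\simeq\Perf(X).
\]
Its image is nonzero and admissible. Since $X$ is connected with trivial canonical bundle, the functor is an equivalence.
\end{proof}

\end{document}
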